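\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb,enumerate}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{remark}[Theorem]{Remark}
\newtheorem{definition}[Theorem]{Definition}

\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbR}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Detailed balance and stationary currents]{Spin models with detailed balance and a stationary current}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask whether a lattice spin system whose flip rates satisfy detailed balance can have a stationary measure which is not reversible. For stochastic Ising models Holley and Stroock excluded this in dimensions one and two, with no assumption of translation invariance, and the higher dimensional case has been open since 1977. For kinetically constrained spin models (KCSM) it has been conjectured to be impossible in any dimension. Here we show that it does happen as soon as $d\ge3$. We construct: i) a nearest neighbor Ising model on $\bbZ^3$, with inhomogeneous couplings and fields taking finitely many values, which has exactly one Gibbs measure but whose Glauber dynamics has a second stationary measure, carrying a non-zero current; ii) for every density, a translation invariant KCSM with positive spectral gap and a stationary measure carrying a current. Both examples derive from one auxiliary model, a tree of metastable rotors connected by gears and driven from infinity. Its analysis uses only entropy production and equilibrium estimates.
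\end{abstract}

\maketitle

\section{Introduction}
A kinetically constrained spin model (KCSM) is a Markov process on $\{0,1\}^{\bbZ^d}$ in which each site is resampled at rate one from a Bernoulli law, but only while a prescribed pattern of vacancies is present around it. The rates satisfy detailed balance with respect to the Bernoulli product measure. Cancrini, Martinelli, Roberto and Toninelli \cite{CMRT} identified the ergodic region of these models through bootstrap percolation and found a general criterion for the positivity of the spectral gap. Such results describe the process in equilibrium. For other initial conditions the first thing to know is the set of stationary measures, and it was observed in \cite{CMRT} that blocked configurations make this set large.

The natural guess is that blocking is the only source of new stationary measures. Kordzakhia and Lalley \cite{KL} studied the translation invariant ones for the North-East model. Martinelli, Shapira and Toninelli \cite{MST} proved that in $d=1$ every stationary measure satisfies detailed balance, and classified those of the East model in all dimensions. They conjectured that every stationary measure of every KCSM is a mixture of product measures conditioned on the outcome of bootstrap percolation. In particular it should be reversible.

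The same question is much older for stochastic Ising models, whose rates are strictly positive and whose reversible measures are the Gibbs measures. Holley \cite{Holley} showed that, for translation invariant models, translation invariant stationary measures are Gibbs. Holley and Stroock \cite{HS} proved that for $d\le2$ \emph{all} stationary measures are Gibbs, even when the interaction is not translation invariant. For $d\le2$, therefore, uniqueness of the Gibbs measure implies ergodicity of the dynamics. To our knowledge it has remained open whether either statement holds for $d\ge3$; see \cite[Ch.~IV]{Liggett} and \cite{JK}. Ergodicity is known there under extra hypotheses, such as uniqueness together with attractiveness \cite{Liggett}, or strong spatial mixing \cite{SZ,SFlour}.

The results of this paper, stated in section \ref{results}, answer these questions in the negative. We first show that the Holley--Stroock theorem fails in every dimension $d\ge3$, already for nearest neighbor pair interactions and heat bath rates, and that it fails in a model with a \emph{unique} Gibbs measure. We then disprove the conjecture of \cite{MST} with a translation invariant KCSM which satisfies the spectral gap criterion of \cite{CMRT}. In both cases the stationary measure carries a current, so that the direction of time can be read off in a finite window.

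The mechanism is easiest to explain in the presence of a conserved charge. On a transient graph a charge can flow forever from a source at the origin to infinity. Our models have no conservation law, so in section \ref{aux} we manufacture an approximate one. We put a rotor on each edge of a tree and let the mismatch between the angles of adjacent rotors play the role of the charge. A rotor at distance $r$ from the origin consists of a fixed number of low temperature Ising squares of side proportional to $\log r$. Turning it costs a factor $r^\epsilon$. A \emph{slip}, which changes the total charge, has an equilibrium probability bounded by a large negative power of $r$.

The difficulty is that the state we are after is not in equilibrium, and no monotonicity is available to show that slips remain rare in it. The entropy production does control them, but only up to the factor $r^\epsilon$. The main new idea is to insert gears, which split each unit of charge in two at every generation of the tree. The force on a single rotor then decays like a power of $r$, and this absorbs the loss. The price is a total current which grows with $r$, and three dimensions leave enough room to carry it. This argument is given in section \ref{proof}. In section \ref{specific} we turn the auxiliary model into a KCSM and into a nearest neighbor Ising model.

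Several ingredients are classical: entropy production for Markov chains \cite{Schnakenberg}, canonical paths \cite{JS,SFlour}, Widom's insertion weights \cite{Widom}, and the simulation of many-body interactions by hidden spins \cite{LB,DC}. Components whose size and reliability grow with the distance from the origin were used, for non-reversible automata, by Tsirelson \cite{Tsirelson}.

Our Ising model is not translation invariant, and our KCSM has rates which vanish. We do not settle the case in which translation invariance and strict positivity are imposed together.

\section{The models}
\subsection{The Markov process}
A configuration $\eta$ assigns one of two values to each site, and $\eta^x$ is obtained from $\eta$ by a flip at $x$. A function is \emph{local} if it depends on finitely many sites. We consider generators of the form
\[
\cL f(\eta)=\sum_x c(x,\eta)\bigl[f(\eta^x)-f(\eta)\bigr]
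\]
with bounded rates of finite range. A probability measure $\nu$ is stationary iff $\nu(\cL f)=0$ for all local $f$. It is reversible iff, for every $x$, the measure $c(x,\eta)\nu(d\eta)$ is invariant under $\eta\mapsto\eta^x$; see \cite[Ch.~I and IV]{Liggett}. Two classes of rates will concern us.

\medskip\noindent
{\bf [1] Stochastic Ising models.} Here $\eta\in\{-1,1\}^{\bbZ^d}$. Given couplings $J_{xy}=J_{yx}$ between nearest neighbors and fields $h_x$, the heat bath rates are
\[
c(x,\eta)=\Bigl(1+\exp\bigl[2\eta_x\bigl(h_x+\textstyle\sum_y J_{xy}\eta_y\bigr)\bigr]\Bigr)^{-1}.
\]
The reversible measures are the Gibbs measures of the Hamiltonian $-\sum J_{xy}\eta_x\eta_y-\sum h_x\eta_x$.

\medskip\noindent
{\bf [2] 0-1 KCSM.} Here $\eta\in\{0,1\}^{\bbZ^d}$, where $0$ means empty, and $q\in(0,1)$. The model is specified by its \emph{influence class} $\cC_0$, a finite collection of finite subsets of $\bbZ^d\setminus\{0\}$. We set $c_x(\eta)=1$ if $x+Y$ is empty for some $Y\in\cC_0$, and $c_x(\eta)=0$ otherwise. The rates are
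\[
c(x,\eta)=c_x(\eta)\bigl(q\eta_x+(1-q)(1-\eta_x)\bigr).
\]
The product measure with density $q$ of vacancies is reversible, and the spectral gap always refers to it. The model is \emph{non-cooperative} if some finite set of vacancies allows every site to be emptied by legal flips.

\subsection{Quantities of interest}
A \emph{local form} is a family of local functions $\omega(x,\cdot)$, identically zero for all but finitely many $x$, such that $\omega(x,\eta^x)=-\omega(x,\eta)$. Its \emph{current} in the state $\nu$ is
\[
J_\nu(\omega)=\sum_x\int c(x,\eta)\,\omega(x,\eta)\,\nu(d\eta).
\]
If $\nu$ is reversible, all currents vanish. We say that $\nu$ \emph{carries a current} if $J_\nu(\omega)>0$ for some local form $\omega$.

\section{Main results}\label{results}
\begin{Theorem}\label{ising}
For every $d\ge3$ there exist nearest neighbor couplings and fields on $\bbZ^d$, taking finitely many values, such that
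\begin{enumerate}[(a)]
\item there is exactly one Gibbs measure;
\item the heat bath dynamics has a stationary measure which carries a current.
\end{enumerate}
In particular this stationary measure is not Gibbs, and the dynamics is not ergodic.
\end{Theorem}

\begin{Theorem}\label{kcsm}
For every $d\ge3$ and $q\in(0,1)$ there exists a non-cooperative 0-1 KCSM on $\bbZ^d$ which, at density $q$, has a positive spectral gap and a stationary measure which carries a current.
\end{Theorem}

\begin{remark}
The rates in Theorem \ref{ising} are bounded away from zero, so by \cite{HS} the condition $d\ge3$ is optimal. The measures appearing in the conjecture of \cite{MST} satisfy detailed balance, so Theorem \ref{kcsm} disproves that conjecture.
\end{remark}

\section{Analysis of an auxiliary model}\label{aux}
The auxiliary model has spins with values in $S=\{-1,1\}$ or $S=\{-1,0,1\}$. The second choice is needed only for Theorem \ref{kcsm}. There are parameters $\kappa,\delta,\beta,\beta'$ and $n$. The number $\kappa>0$ is arbitrary. We then choose, in this order, $\delta$ small, $\beta$ large, $\beta'\in[\beta/2,\beta]$ arbitrary, and a large integer $n$ divisible by four.

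\subsection{The tree and the rotors}
Let
\[
b=2^{10},\qquad \ell_k=2^{6k},\qquad w_k=2+\lceil 1000k/n\rceil .
\]
Note that $w_k\le w_{k+1}\le2w_k$. Our tree is directed away from its root $o$, which is the only vertex of level $0$. We write $e^-$ and $e^+$ for the tail and the head of an edge $e$. For $k\ge1$, level $k$ consists of $b^k$ \emph{wires}, each of them a path with $\ell_k$ edges. The vertices of a wire are the heads of its edges, and the last one is its \emph{end}. The root also counts as an end. Each end of level $k-1$ is the starting point of $b$ wires of level $k$. The first edge of a wire is called a \emph{link}. The gears are encoded in the following function on the vertices:
\[
\partial e=\begin{cases}2\cdot\one_{e^+}-\one_{e^-}&\text{if $e$ is a link,}\\ \one_{e^+}-\one_{e^-}&\text{otherwise.}\end{cases}
\]

An edge $e$ of level $k$ carries $n$ \emph{blocks}, labelled by $j\in\bbZ/n\bbZ$. Each block is a $w_k\times w_k$ square of spins. Its first column faces $e^-$ and its last column faces $e^+$. The \emph{rotation} $R_e$ moves the content of block $j$ to block $j+1$, for all $j$. The energy of a block $B$ in the configuration $s$ is
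\[
H_B(s)=\beta\,\#\{\text{bonds $xy$ of $B$}: s_xs_y=-1\}+\beta'\,\#\{x\in B: s_x=0\}.
\]

For $t\in\{-1,1\}^{\bbZ/n\bbZ}$ set $z(t)=\sum_jt_je^{2\pi ij/n}$, and let $z^*$ be the maximum of $|z(t)|$. Let $v$ be a vertex and suppose that such a vector $t_e$ is given for each edge $e\ni v$. Put $z_e=z(t_e)$ and $\theta_e=\arg z_e$, with $\arg0=0$. Define
\begin{gather*}
\phi_v=\sum_{e\ni v}\partial e(v)\,\theta_e \pmod{2\pi},\qquad \phi_v\in(-\pi,\pi],\\
U_v(t)=\chi_v\,\phi_v^2+50\sum_{e\ni v}(z^*-|z_e|),\qquad \chi_v=\min\Bigl(\frac n{10},\ \min_{e\ni v}|z_e|\Bigr).
\end{gather*}
We think of $\phi_v$ as the charge at $v$. Since $\chi_v\le|z_e|$, the function $\chi_v\phi_v^2$ is Lipschitz in each variable $z_e\in\mathbb C$, with constant $\pi^2+4\pi<23$. If the array $t$ contains zeros, let $U_v(t)$ be the minimum over all ways of replacing them by signs. Finally set $h_v=\kappa\lfloor U_v/\kappa\rfloor$.

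For $v$ of level $k$ and $1\le y\le w_k$, let $t^{v,y}$ be the array of the spins at height $y$ in the columns which face $v$. The Hamiltonian is
\begin{equation}\label{H}
H=\sum_BH_B+\sum_vH_v,\qquad H_v(s)=\sum_{y=1}^{w_k}h_v(t^{v,y}).
\end{equation}
It has an exact symmetry:
\begin{equation}\label{gauge}
H_v\ \text{ is invariant under }\prod_{e\ni v}R_e^{j_e}\ \text{ whenever }\sum_{e\ni v}j_e\,\partial e(v)=0.
\end{equation}

\subsection{Finite volume and conventions}
Fix $N\ge2$. Edges of level at most $N$ are called \emph{inner}, and links of level $N+1$ are called \emph{outer}. The configuration of an outer link is restricted to the $n$ rotations of a fixed configuration in which every block is constant and the $n$ signs satisfy $|z|=z^*$. We keep in \eqref{H} the blocks of the inner edges and the vertices of level at most $N$. Let $\mu$ be the probability measure proportional to $e^{-H}$, and $\|\cdot\|$ the norm of $L^2(\mu)$. Let $\mu_B$ denote conditional expectation given the spins outside the block $B$. For an inner edge set
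\[
\cE_e(g)=\sum_{s,s'}\mu(s)\bigl(g(s')-g(s)\bigr)^2,
\]
where the sum is over the pairs which differ in exactly one spin, belonging to $e$.

The letters $c,C$ denote positive constants which depend only on $\kappa$. The letter $K$ denotes constants which may depend on all the parameters, but not on the level or on $N$. We write $M_k$ for any factor of the form
\[
K\,w_k^C\exp\bigl(C(\beta+\delta^{1/4}n)\,w_k\bigr).
\]
All of these may change from line to line. Only finitely many constants $C$ occur in the paper, and $w_k\le3+1000k/n$. By taking $\delta$ small and $n/\beta$ large we therefore ensure that
\begin{equation}\label{moderate}
M_k\le K(3/2)^k
\end{equation}
for every such factor.

\subsection{Turning a rotor}
\begin{Lemma}\label{sweep}
Let $e$ be an inner edge of level $k$ and $B$ one of its blocks. Let $\Phi$ be either $R_e^{\pm1}$ or the reversal $s_B\mapsto-s_B$. Then $|H\circ\Phi-H|\le Cw_k$ and, for every $g$,
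\[
\|g\circ\Phi-g\|^2\le M_k\,\cE_e(g),\qquad \|g-\mu_Bg\|^2\le M_k\,\cE_e(g).
\]
More precisely, the rotation of any edge, inner or outer, changes $H_v$ by at most $Cw_k$ when $v$ has level $k$.
\end{Lemma}
\begin{proof}
Write $w=w_k$. The rotation $R_e$ is a product of $n-1$ exchanges of consecutive blocks, which carry the last block down to the first position. Any initial portion of this product preserves $\sum H_B$. At a given height it multiplies some summands of $z$ by $e^{2\pi i/n}$ and displaces one more. It thus changes $z$ by at most $2\pi+2$, however the zeros are replaced by signs, and it changes each $h_v$ by at most $C$. The same conclusions hold for $R_e^{-1}$ and for the reversal. This proves the bounds on the energy.

Now perform each exchange, or the reversal, one spin at a time in lexicographic order. At any moment the modified and unmodified parts of a block are joined by at most $w+1$ bonds. Hence the energy never exceeds its initial value by more than $C\beta w$. The path has at most $2nw^2$ steps. The step number and the current configuration determine the initial one up to three choices. The Cauchy--Schwarz inequality gives the bound on $\|g\circ\Phi-g\|^2$.

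The last inequality is the usual canonical path estimate. Given the outside of $B$, the terms $H_v$ act on $B$ as single site fields. Join two configurations $s,s'$ of $B$ by changing the spins in lexicographic order. Let $\xi$ be the configuration at a given step and $\xi^*$ the complementary one, which takes from $s$ what $\xi$ takes from $s'$ and vice versa. The step number and $(\xi,\xi^*)$ determine $(s,s')$, and $\mu_B(s)\mu_B(s')\le e^{C\beta w}\mu_B(\xi)\mu_B(\xi^*)$. Apply Cauchy--Schwarz and sum over $\xi^*$.
\end{proof}

\subsection{Pure blocks}
Consider the $2w$ spins in the first and last columns of a block of side $w$. The \emph{sign} of the block is $+1$ if their sum is non-negative, and $-1$ otherwise. The block is \emph{pure} if all but at most $\delta w$ of these spins are equal to its sign. An edge is \emph{clean} if at most $\delta n$ of its blocks are impure.

From now on $t_e$ denotes the vector of the signs of the blocks of $e$. In this way $z_e$, $\theta_e$ and $\phi_v$ become functions of $s$. Changing one entry of an array changes $U_v$ by at most $C$. Therefore, if $v$ has level $k$ and all the edges at $v$ are clean,
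\begin{equation}\label{reduced}
|H_v(s)-w_kU_v(t)|\le C\delta nw_k .
\end{equation}
This remains true if $t$ is modified on the impure blocks.

\begin{Lemma}\label{pure}
If $\beta$ is large enough, depending on $\kappa$ and $\delta$, then a block $B$ of side $w$ is impure with probability at most $e^{-w/\delta}$. This holds under $\mu_B$, for every configuration outside $B$, and under the measure proportional to $e^{-H_B}$.
\end{Lemma}
\begin{proof}
The terms $H_v$ change probabilities by a factor at most $e^{Cw}$. It is thus enough to prove the bound $e^{-(C+1/\delta)w}$ for the measure proportional to $e^{-H_B}$.

We use a random cluster representation (see e.g.\ \cite{GHM}). Each bond $xy$ is either closed, with weight $e^{-\beta}$, or open, with weight $(1-e^{-\beta})\one_{\{s_xs_y\ne-1\}}$. Summing over the signs gives a factor $2$ for each open cluster of non-zero sites. Given the rest of the zero set and of the bonds, a site is therefore zero, or a bond is closed, with probability at most $\epsilon=8e^{-\beta/2}$. Call a bond \emph{broken} if it is closed or has a zero endpoint. Then $m$ given bonds are all broken with probability at most $(3\epsilon^{1/4})^m$. Sites joined by a path of unbroken bonds carry the same non-zero spin.

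Let $\Gamma$ be the union of those connected components of broken dual bonds which reach the boundary of $B$. Two boundary sites which are not joined by unbroken bonds are separated by a dual path in $\Gamma$. A component with $m<w/2$ bonds cuts off at most $Cm$ boundary sites. Hence, if $|\Gamma|<c\delta w$, all but at most $\delta w$ boundary sites lie in a single unbroken cluster, and $B$ is pure. There are at most $2^{4w}C^m$ possible sets $\Gamma$ with $m$ bonds. So $B$ is impure with probability at most $2^{4w}\sum_{m\ge c\delta w}(C\epsilon^{1/4})^m$, which is small enough when $\beta$ is large.
\end{proof}

\subsection{Slips}
The charge at $v$ can fail to follow the adjacent rotors only on the event
\[
\cB_v=\bigl\{|z_e|\le n/10\ \text{ for some }e\ni v\bigr\}\cup\bigl\{|\phi_v|\ge\pi-100/n\bigr\}.
\]
Write $e\sim v$ if $e$ is an inner edge incident to $v$ or to a neighbor of $v$. The next estimate holds for an arbitrary state $g^2\mu$.

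\begin{Proposition}\label{slip}
If $v$ has level $k\in[1,N]$ and $\|g\|=1$, then
\[
\|\one_{\cB_v}g\|^2\le M_k\sum_{e\sim v}\cE_e(g)+Ke^{-nw_k/50}.
\]
\end{Proposition}
\begin{proof}
We first deal with the edges $e\sim v$ which are not clean. Let $B$ be a block of $e$, of side $w\ge w_k/2$, and let $E$ be an event which does not depend on $B$. By Lemmas \ref{sweep} and \ref{pure},
\[
\|\one_E\one_{\{B\text{ impure}\}}g\|\le\|g-\mu_Bg\|+e^{-w/2\delta}\|\one_E\,\mu_Bg\|\le\sqrt{M_k\cE_e(g)}+e^{-w/2\delta}\|\one_Eg\|.
\]
Iterate over $\lceil\delta n\rceil$ blocks and sum over their choice. This gives
\begin{equation}\label{unclean}
\|\one_{\{e\text{ not clean}\}}g\|^2\le M_k\cE_e(g)+Ke^{-nw_k/2}.
\end{equation}
Outer links are always clean, and they have $|z_e|>n/10$.

Now fix the signs $t$ on all the edges incident to $v$ or to a neighbor of $v$, in such a way that $\cB_v$ holds. There are at most $K$ choices. We will find an inner edge $e$ joining $v$ to some vertex $v'$, of level $k'$, and at most $n$ successive maps acting on $e$ as in Lemma \ref{sweep}, with the following property. Along the sequence $w_kU_v+w_{k'}U_{v'}$ never rises by more than $Cw_k$, and at the end it has dropped by at least $(n/40-C)w_k$.

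\smallskip
\emph{Case 1: $|z_e|\le n/10$ for some $e\ni v$.} Call an index $j$ \emph{wrong} if $t_{e,j}\cos(2\pi j/n-\theta_e)\le-1/2$. About two thirds of the cosines have modulus at least $1/2$. Thus, if no index is wrong,
\[
|z_e|=\sum_jt_{e,j}\cos(2\pi j/n-\theta_e)\ge n/6-C.
\]
Reversing a wrong block moves $z_e$ by $2$ and increases $|z_e|$ by at least $1$. It therefore lowers both $U_v$ and $U_{v'}$ by at least $50-46$. Since $n/10+n/20<n/6-C$, we can do this $\lfloor n/40\rfloor$ times.

\smallskip
\emph{Case 2: $|z_e|>n/10$ for all $e\ni v$, and $|\phi_v|\ge\pi-100/n$.} Take an edge $e\ni v$ which is not a link, so that $k'=k$. We rotate it $n/4$ times, in the direction in which $|\phi_{v'}|$ initially decreases, or in either direction if $\phi_{v'}=0$. The moduli $|z|$ do not change, and $\chi_{v'}\le n/10=\chi_v$. After a rotation by an angle $\vartheta\le\pi/2$, the quantity $\phi_{v'}^2$ has increased by at most $\vartheta^2$, while $|\phi_v|\le\pi-\vartheta+100/n$. The change of $U_v+U_{v'}$ is then at most
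\[
\frac n{10}\bigl[(\pi-\vartheta)^2-\pi^2+\vartheta^2\bigr]+C=-\frac n5\,\vartheta(\pi-\vartheta)+C,
\]
as required.

\smallskip
Let $\Psi_0=\mathrm{id},\Psi_1,\dots,\Psi_m$ be the successive compositions of these maps. They are bijections and they preserve cleanliness. Let $E$ be the event that the signs are $t$ and all the edges involved are clean. By \eqref{reduced}, on $E$ we have
\[
H\circ\Psi_i\le H+C\delta nw_k\quad\text{for all }i,\qquad H\circ\Psi_m\le H-nw_k/50.
\]
The first bound and Lemma \ref{sweep} give $\|\one_E(g\circ\Psi_i-g\circ\Psi_{i-1})\|^2\le M_k\cE_e(g)$. The second gives $\|\one_E\,g\circ\Psi_m\|^2\le e^{-nw_k/50}$. Use the triangle inequality, sum over $t$, and add \eqref{unclean}.
\end{proof}

\section{Construction of the stationary current}\label{proof}
\subsection{Realizations}
To treat both theorems at once we allow the spins $s$ to be functions of finer variables. A \emph{term} is a bond of a block, or one of the summands $h_v(t^{v,y})$. We identify it with the set $A$ of spins on which it depends. Each spin belongs to at most five terms.

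\begin{definition}\label{real}
A \emph{realization} of the auxiliary model is a spin flip process on a countable set $V$, together with a partition of $V$ into sets $V_x$ and $V_A$, indexed by the spins and by the terms, with the following properties.
\begin{enumerate}[(a)]
\item We are given probability kernels $\pi_x(\eta_{V_x}|s_x)$ and $\pi_A(\eta_{V_A}|s_A)$. The measures $\pi_x(\cdot|s_x)$, $s_x\in S$, have disjoint supports. A configuration $\eta$ is called \emph{admissible} if, for some $s$, all the factors of the formal weight
\begin{equation}\label{pi}
\pi(\eta)=e^{-H(s)}\prod_x\pi_x(\eta_{V_x}|s_x)\prod_A\pi_A(\eta_{V_A}|s_A)
\end{equation}
are positive. In that case $s$ is determined by $\eta$.
\item The flips preserve admissibility and satisfy detailed balance with respect to $\pi$. The rate at a site of $V_A$ is a function of the pair $(\eta_{V_A},s_A)$. The rate at a site of $V_x$ is a function of $\eta_{V_x}$ and of these pairs for $A\ni x$.
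\item Let $\bar V_x=V_x\cup\bigcup_{A\ni x}V_A$. Two admissible configurations which agree outside $\bar V_x$ are connected by flips of positive rate inside $\bar V_x$.
\item The sets $V_x$ and $V_A$ have bounded size. The kernels and the rates take finitely many values.
\end{enumerate}
\end{definition}

For $S=\{-1,1\}$, the heat bath dynamics of $H$ is a realization with $V_x=\{x\}$ and $V_A=\emptyset$. From now on the constants $K$ may also depend on the realization.

\begin{Theorem}\label{main}
Every realization has a stationary measure, supported on admissible configurations, which carries a current.
\end{Theorem}

The rest of this section is the proof. We turn the outer links by force, show that this produces entropy at a rate bounded away from zero, and then show that the entropy is produced near the root.

\subsection{The driven chain}
Fix $\Lambda>0$, and let $N$ be so large that $\tau=\Lambda2^{-N}\le1$. The constants $K$ will not depend on $\Lambda$. A state $\eta$ of the driven chain consists of the configurations of the outer links and of the variables in $V_x$ and $V_A$, for the inner spins $x$ and the terms $A$ present in finite volume. On these states \eqref{pi} defines a probability measure $\pi$, under which $s$ has law $\mu$.

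The chain performs the flips of the realization. In addition, each outer link $e$ makes the jump $s\to R_e^{\pm1}s$ at rate
\[
e^{\pm\tau/2}\min\bigl(1,\ \mu(R_e^{\pm1}s)/\mu(s)\bigr).
\]
At such a jump the variables $\eta_{V_A}$ of the terms of $H_{e^-}$ are resampled from $\pi_A$, given the new value of $s$. The chain is irreducible by (c). Let $\nu_N$ be its stationary measure, and let $g^2\mu$, with $g\ge0$, be the law of $s$ under $\nu_N$.

Let $a(\eta,\eta')$ be $\nu_N(\eta)$ times the rate of the jump $\eta\to\eta'$, and put $a'(\eta,\eta')=a(\eta',\eta)$. Sums below run over ordered pairs. For an antisymmetric function $\omega(\eta,\eta')$ let $J(\omega)=\sum a\,\omega$. Stationarity means that $J(dQ)=0$ for every function $Q$, where $dQ(\eta,\eta')=Q(\eta')-Q(\eta)$. The \emph{entropy production} is
\[
\Sigma=\sum a\log(a/a').
\]
Let $F=\pm\tau$ on the jumps $R_e^{\pm1}$ of the outer links, and $F=0$ on the flips. By detailed balance, $\log(a/a')=F-d\log(\nu_N/\pi)$. Therefore
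\begin{equation}\label{power}
\Sigma=J(F).
\end{equation}

\begin{Lemma}\label{entropy}
For every antisymmetric $\omega$ we have $J(\omega)^2\le\Sigma\sum a\,\omega^2$. Moreover
\[
\sum_{e\ \mathrm{inner}}\cE_e(g)\le K\Sigma,\qquad \sum_{e\ \mathrm{outer}}\|g\circ R_e-e^{\tau/2}g\|^2\le M_N\Sigma .
\]
\end{Lemma}
\begin{proof}
Since $(x-y)\log(x/y)\ge4(\sqrt x-\sqrt y)^2$,
\begin{equation}\label{fisher}
\sum\bigl(\sqrt a-\sqrt{a'}\bigr)^2\le\Sigma/2 .
\end{equation}
The first claim follows from $J(\omega)=\frac12\sum(a-a')\omega$ and Cauchy--Schwarz.

Let $f=\nu_N/\pi$, so that $g^2=\pi(f|s)$. Suppose that $s$ and $s'$ differ only at the inner spin $x$. Couple $\eta\sim\pi(\cdot|s)$ and $\eta'\sim\pi(\cdot|s')$ so that they agree outside $\bar V_x$. By the triangle inequality in $L^2$,
\[
\bigl(g(s')-g(s)\bigr)^2\le\mathbb E\bigl(\sqrt{f(\eta')}-\sqrt{f(\eta)}\bigr)^2 .
\]
By (c) and (d), $\eta$ and $\eta'$ are joined by at most $K$ flips in $\bar V_x$. Along this path the weight $\pi$ changes by a factor at most $K$, and the rates are at least $1/K$. After multiplication by $\mu(s)$ and summation over $s,s'$, we get at most $K$ times the contribution of the flips in $\bar V_x$ to \eqref{fisher}. Each site lies in at most $K$ of the sets $\bar V_x$, and the second claim follows.

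For an outer link let $m=\min(\mu(s),\mu(R_es))$, so that $m\ge e^{-Cw_N}\mu(s)$. The total flux from $s$ to $R_es$ is $me^{\tau/2}g(s)^2$, and the opposite flux is $me^{-\tau/2}g(R_es)^2$. Merging jumps can only decrease the left side of \eqref{fisher}, again by the triangle inequality. This gives the last claim.
\end{proof}

\subsection{The entropy production does not vanish}
\begin{Proposition}\label{lower}
$\Lambda\le K(1+\sqrt\Sigma)$.
\end{Proposition}
\begin{proof}
For $j\in\bbZ$, let $H_v^{(j)}$ be $H_v$ composed with $\prod_eR_e^{j_e}$, where $\sum_ej_e\,\partial e(v)=j$. By \eqref{gauge} the choice of the $j_e$ is irrelevant. For an integer valued function $\alpha$ on the vertices define the insertion weight
\[
W_\alpha=\exp\sum_v\bigl(H_v-H_v^{(\alpha(v))}\bigr),
\]
and write $W_v$ when $\alpha=\one_v$. We will only use functions $\alpha\ge0$ of total mass one or two. If such an $\alpha$ is supported on levels at most $k$, then $W_\alpha\le e^{Cw_k}$ by Lemma \ref{sweep}.

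Directly from the definitions,
\[
\mu(s)\,W_{\alpha+\partial e}(s)=\mu(R_es)\,W_\alpha(R_es).
\]
Hence, for an inner edge $e$ of level $k$ and $\alpha,\alpha+\partial e$ as above, Cauchy--Schwarz and Lemma \ref{sweep} give
\begin{equation}\label{widom}
\bigl|\nu_N(W_{\alpha+\partial e})-\nu_N(W_\alpha)\bigr|=\bigl|\mu\bigl(W_{\alpha+\partial e}\,(g^2-g^2\circ R_e)\bigr)\bigr|\le M_k\sqrt{\cE_e(g)}.
\end{equation}
Similarly, if $e$ is an outer link and $v=e^-$, then $\nu_N(W_v)=\mu(g^2\circ R_e)$ and
\begin{equation}\label{widomout}
\bigl|\nu_N(W_v)-e^\tau\bigr|\le M_N\|g\circ R_e-e^{\tau/2}g\|.
\end{equation}

Consider a wire of level $k$ which starts at $p$ and ends at $p'$. Let $D$ be the sum of $\sqrt{\cE_e(g)}$ over its edges, and let $\overline W$ be the average of $W_x$ over its $\ell_k$ vertices. Crossing the link turns a unit charge at $p$ into two units at the first vertex. These can then be moved to any two vertices $x,y$ of the wire. By \eqref{widom},
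\[
\bigl|\nu_N(W_p)-\nu_N(W_{\one_x+\one_y})\bigr|\le M_kD,\qquad \bigl|\nu_N(\overline W)-\nu_N(W_{p'})\bigr|\le M_kD.
\]
For $x\ne y$ we have $W_{\one_x+\one_y}=W_xW_y$. Average over $x$ and $y$, and use $\overline W^2-1\ge2(\overline W-1)$:
\[
\nu_N(W_p)-1\ \ge\ 2\bigl(\nu_N(W_{p'})-1\bigr)-M_k\bigl(D+1/\ell_k\bigr).
\]

Let $u_k$ be the average of $\nu_N(W_p)-1$ over the ends $p$ of level $k$. By Cauchy--Schwarz and Lemma \ref{entropy}, the average of $D$ over the wires of level $k$ is at most $(K\Sigma\,\ell_k/b^k)^{1/2}=4^{-k}\sqrt{K\Sigma}$. Therefore
\[
u_{k-1}\ge2u_k-M_k4^{-k}(1+\sqrt\Sigma).
\]
In the same way \eqref{widomout} gives $u_N\ge\tau-M_N4^{-N}\sqrt\Sigma$. It follows that
\begin{equation}\label{series}
u_0\ge2^N\tau-(1+\sqrt\Sigma)\sum_{k\le N}2^kM_k4^{-k}.
\end{equation}
The sum is bounded by \eqref{moderate}. Since $2^N\tau=\Lambda$ and $u_0\le e^{Cw_0}$, we are done.
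\end{proof}

We now fix $\Lambda$ so large that $\Sigma\ge1$ for all $N$ with $\tau\le1$.

\subsection{The entropy production does not escape to infinity}
For a jump $\eta\to\eta'$, let $\omega_e$ be the representative in $(-\pi,\pi)$ of $\theta_e(\eta')-\theta_e(\eta)$ modulo $2\pi$. If this difference is $\pi$, put $\omega_e=0$. Then $\omega_e$ is antisymmetric, and its current is the mean angular velocity of the rotor on $e$. For $1\le k\le N+1$ let
\[
\omega^{(k)}=2^{1-k}\sum_{e\ \text{link of level }k}\omega_e .
\]

\begin{Proposition}\label{local}
There exists $k_0$ such that $J(\omega^{(k_0)})\ge\pi/(\Lambda n)$ for all large $N$.
\end{Proposition}
\begin{proof}
An outer link turns in steps of $2\pi/n$. Hence $F=\frac{\Lambda n}{2\pi}\,\omega^{(N+1)}$, and \eqref{power} becomes
\begin{equation}\label{outer}
J(\omega^{(N+1)})=\frac{2\pi}{\Lambda n}\,\Sigma .
\end{equation}

Define the slip at $v$ by
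\[
\gamma_v=d\phi_v-\sum_{e\ni v}\partial e(v)\,\omega_e .
\]
A jump changes at most one vector $t_e$, either in one entry or by one rotation. So $|\gamma_v|\le4\pi$, and $\gamma_v\ne0$ for at most two vertices. If the jump starts outside $\cB_v$, then $|\omega_e|\le21/n$ for $e\ni v$. In that case $\phi_v$ does not cross the value $\pi$, and $\gamma_v=0$.

Let $k(v)$ be the level of $v$, and set
\[
Q=\sum_{k_0\le k(v)\le N}2^{-k(v)}\phi_v,\qquad \gamma=\sum_{k_0\le k(v)\le N}2^{-k(v)}\gamma_v .
\]
The weights $2^{-k(v)}$ are chosen so that $\sum_v2^{-k(v)}\partial e(v)=0$ for every edge, links included. Only the links of levels $k_0$ and $N+1$ therefore survive in $dQ$:
\[
dQ=\omega^{(k_0)}-\omega^{(N+1)}+\gamma .
\]
Since $J(dQ)=0$, we obtain from \eqref{outer}
\begin{equation}\label{balance}
J(\omega^{(k_0)})=\frac{2\pi}{\Lambda n}\,\Sigma-J(\gamma).
\end{equation}

The total rate of the jumps which change $t_e$ for some $e\ni v$ is at most $Kw_{k(v)}$. Level $k$ has $2^{16k}$ vertices, and $e^{-nw_k/50}\le e^{-20k}$. By Proposition \ref{slip}, Lemma \ref{entropy} and \eqref{moderate},
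\begin{equation}\label{activity}
\begin{split}
\sum a\,\gamma^2&\le K\sum_{k_0\le k(v)\le N}4^{-k(v)}\,w_{k(v)}\,\|\one_{\cB_v}g\|^2\\
&\le\sum_{k\ge k_0}4^{-k}M_k\bigl(\Sigma+2^{16k}e^{-20k}\bigr)\le K2^{-k_0}\,\Sigma ,
\end{split}
\end{equation}
where we used $\Sigma\ge1$. Lemma \ref{entropy} now gives $|J(\gamma)|\le K2^{-k_0/2}\,\Sigma$. Choose $k_0$ so that $K2^{-k_0/2}\le\pi/(\Lambda n)$, and conclude by \eqref{balance}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Extend each $\nu_N$ in any way to a measure on admissible configurations of $V$. Let $\nu$ be a weak limit point as $N\to\infty$. If $f$ is local and $N$ is large, the generator of the driven chain acts on $f$ as $\cL$ does. Hence $\nu(\cL f)=0$, and $\nu$ is stationary. Restricted to flips, $\omega^{(k_0)}$ is a local form which does not depend on $N$. By Proposition \ref{local}, $J_\nu(\omega^{(k_0)})\ge\pi/(\Lambda n)$.
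\end{proof}

\section{Specific models}\label{specific}
We take $d=3$ for the geometry, and regard $\bbZ^3$ as a subset of $\bbZ^d$ when $d>3$.

\subsection{Placing the tree in $\bbZ^3$}
\begin{Lemma}\label{place}
There is a map from the spins of the auxiliary model to $\bbZ^3$ which is at most $K$-to-one and sends every term to a set of diameter at most $K$.
\end{Lemma}
\begin{proof}
Label the wires of level $k$ by $p\in\{0,\dots,32^k-1\}^2$, in such a way that the parent of $p$ has label $\bar p=\lfloor p/32\rfloor$. The root has label $(0,0)$. Superpose the $n$ blocks of each edge, and number the columns along a wire by $i=1,\dots,\ell_kw_k$. With $u=i/(\ell_kw_k)$, send the spins of column $i$ at height $y$ to the integer part of
\[
\Bigl((1-u)\,2^{k-1}\bar p+u\,2^kp+(y,0),\ \ i+\sum_{1\le j<k}\ell_jw_j\Bigr)\in\bbR^2\times\bbR .
\]
Since $2^k32^k=\ell_k$, consecutive columns are at bounded distance, also where a wire branches. So the terms have bounded diameter. If the labels of the parents of two wires differ by $m$ in one coordinate, the axes of these wires stay at distance at least $2^{k-1}m$ in that coordinate. As $w_k\le K2^k$, each point is covered at most $K$ times.
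\end{proof}

After a dilation, the sites of any realization can therefore be placed \emph{injectively} in $\bbZ^3$, with rates of finite range.

\subsection{The kinetically constrained model}
\begin{proof}[Proof of Theorem \ref{kcsm}]
Take $S=\{-1,0,1\}$, $\kappa=\log(1/q)$, $\beta=m\kappa$ with $m$ a large integer, and $\beta'=\log(q^{-m}-1)$. The energy of each term has the form $\kappa N_A(s_A)$, where $N_A$ is a bounded non-negative integer. By the definition of $U_v$ as a minimum, $N_A$ does not increase when a sign is replaced by zero.

We first build an inhomogeneous constrained model. Let $V_x$ consist of two groups $V_x^+$ and $V_x^-$ of $m$ sites each. Let $V_A$ consist of $\max N_A$ sites, in a fixed order. A configuration $\eta\in\{0,1\}^V$ is admissible if the following two conditions hold.
\begin{enumerate}[(i)]
\item For each $x$, at most one of the groups $V_x^\pm$ contains a particle. We set $s_x=\pm1$ if $V_x^\pm$ does, and $s_x=0$ if neither does.
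\item For each $A$, the first $N_A(s_A)$ sites of $V_A$ are empty.
\end{enumerate}
Under the Bernoulli measure, the value $s_x=0$ has weight $q^m/(1-q^m)=e^{-\beta'}$ relative to either sign. Given $s$, condition (ii) has probability $e^{-\kappa N_A}$. So the Bernoulli weight of admissible configurations has the form \eqref{pi}.

Removing a particle preserves admissibility. Let the constraint at a site $i\in V$ be that the conditions which involve $i$ hold when $i$ is occupied. For $i\in V_x$ this includes condition (i) at the spins which share a term with $x$, and for $i\in V_A$ at the spins of $A$. This constraint does not depend on $\eta_i$, and it is preserved by adding vacancies. It is thus described by an influence class. In an admissible configuration every particle can be legally removed, and every such move can be reversed. This gives (c) of Definition \ref{real}, and the other properties are immediate. By Theorem \ref{main} the model has a stationary measure which carries a current.

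It remains to restore translation invariance. Place $V$ injectively in $\bbZ^d$ as explained above. Up to translation there are finitely many influence classes, say $\cC^1,\dots,\cC^T$. Let $r(i)$ be the index of the class of the site $i$, and let $L=2T+5$. Define
\[
\cC_0=\bigl\{\{\vec e_1,\,r\vec e_2\}\cup LY:\ 1\le r\le T,\ Y\in\cC^r\bigr\}\ \cup\ \bigl\{\pm\{\vec e_j,2\vec e_j,3\vec e_j\}:\ 1\le j\le d\bigr\}.
\]
Consider the configurations which carry $\eta_i$ at $Li$, have vacancies at $Li+\vec e_1$ and $Li+r(i)\vec e_2$ for all $i\in V$, and are occupied everywhere else. They contain no three consecutive vacancies on a line. Moreover, $x+\vec e_1$ and $x+r\vec e_2$ are both empty if and only if $x=Li$ and $r=r(i)$ for some $i\in V$. Hence the sites outside $LV$ never flip, and the sites of $LV$ evolve as the inhomogeneous model. Its stationary measure is therefore stationary for the KCSM with influence class $\cC_0$, and it carries the same current.

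Finally we check the spectral gap. Because of the second group of sets in $\cC_0$, an empty cube of side three allows any box containing it to be emptied by flips inside the box. So the model is non-cooperative, and a large cube is internally spanned with probability tending to one. The set $\{\vec e_1,2\vec e_1,3\vec e_1\}$ makes the chain in a cube ergodic when the adjacent cubes in the positive directions are empty. These are the two hypotheses of \cite[Corollary 3.5]{CMRT}, whose conclusion is that the gap is positive.
\end{proof}

\subsection{The nearest neighbor Ising model}
Take $S=\{-1,1\}$ and $\kappa=1$. Theorem \ref{main} and Lemma \ref{place} already give a non-Gibbs stationary measure for a bounded interaction of finite range on $\bbZ^3$. We now reduce it to nearest neighbor pairs. The reduction has to be exact, because of \eqref{gauge}.

\begin{Lemma}\label{gadget}
Let $A$ be a finite set and $h:\{-1,1\}^A\to\bbR$. There is an Ising model, with pair couplings and fields, on a finite graph of maximal degree three, with the following properties. The elements of $A$ are vertices of degree one, and the sum of the Boltzmann weights over the other spins is proportional to $e^{-h(s_A)}$.
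\end{Lemma}
\begin{proof}
We may assume $h<0$. For each $\zeta\in\{-1,1\}^A$ add a variable $u_\zeta\in\{0,1\}$ with energy
\[
u_\zeta\bigl(J\,\#\{x\in A:s_x\ne\zeta_x\}-\log(e^{\rho_\zeta}-1)\bigr),
\]
where $\rho_\zeta>0$. This is a pair interaction with fields. As $J\to\infty$, the sum of the weights over $u$ tends to $e^{\rho_{s}}$.

Next replace each vertex by a path of copies. Each copy takes over at most one of the original edges, and a disagreement between consecutive copies costs an energy $J'$. The original spin $s_x$ is an endpoint of its path and has no other edge. Let $G_s(\rho)$ be the logarithm of the resulting partition function given $s$. As $J'\to\infty$ and then $J\to\infty$, the map $G$ tends to the identity, uniformly on a small ball centered at $-h$. For large $J$ and $J'$, the continuous map $\rho\mapsto\rho-G(\rho)-h$ sends this ball into itself. Brouwer's theorem gives $\rho$ with $G(\rho)=-h$.
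\end{proof}

\begin{proof}[Proof of Theorem \ref{ising}(b)]
There are finitely many different functions $h_v$. Replace each term $h_v(t^{v,y})$ by the graph of Lemma \ref{gadget}. The bonds of the blocks are Ising couplings already. We obtain an Ising model on a graph $G$ of maximal degree five. By Lemma \ref{place} there is an injective map $p$ from its vertices to $\bbZ^3$ for which the edges have bounded length.

We now draw a subdivision of $G$ inside $\bbZ^3$. Color the edges with finitely many widely spaced positive integers, so that edges within a large fixed distance have different colors. Let $L$ be much larger than all the colors. For a color $\mathsf c$, let $\mathbb L_{\mathsf c}$ be the set of points with at least two coordinates equal to $\mathsf c$ modulo $L$. These sets are pairwise disjoint grids of lines. Route an edge $uu'$ of color $\mathsf c$ along a shortest path in $\mathbb L_{\mathsf c}$ from $Lp(u)+(\mathsf c,\mathsf c,\mathsf c)$ to $Lp(u')+(\mathsf c,\mathsf c,\mathsf c)$. Different routes are disjoint. Finally put $u$ at $Lp(u)$, and join it to its at most five routes by disjoint paths which avoid all the other routes. This can be done within distance $L/3$, since the only obstacles there are the lines through the widely spaced points $Lp(u)+(\mathsf c,\mathsf c,\mathsf c)$.

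Each edge has become a path of bounded length. If its coupling was $J$, give the path couplings $J_1,\dots,J_m$ with $\prod_i\tanh J_i=\tanh J$. Summing over the new spins restores the coupling $J$. Set all the remaining couplings and fields of $\bbZ^d$ equal to zero. Only finitely many values have been used.

Let $V_x=\{x\}$, and let $V_A$ be the set of new spins introduced for the term $A$. The heat bath dynamics on these sites is a realization. The unused sites flip independently. The product of the measure given by Theorem \ref{main} and of the uniform measure on the unused sites is thus stationary, and it carries a current.
\end{proof}

\subsection{Uniqueness of the Gibbs measure}
Under any Gibbs measure of the model just constructed, $s$ is distributed according to a Gibbs measure for $H$. The conditional law of the other spins given $s$ is prescribed. Theorem \ref{ising}(a) therefore follows from the next result.

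\begin{Proposition}
For $S=\{-1,1\}$ and $\kappa=1$, the Hamiltonian \eqref{H} has a unique Gibbs measure.
\end{Proposition}
\begin{proof}
Let $k$ be large and $w=w_k$. In a wire of level $k$, the edges other than the link are joined by $\ell_k-2$ identical vertices $v$. Let $m$ be the probability measure proportional to $e^{-\sum H_B}$ on the configurations $\xi$ of one edge, and let $R$ be their rotation. Define the transfer operator
\[
Tf(\xi)=\sum_{\xi'}e^{-H_v(\xi,\xi')}f(\xi')\,m(\xi').
\]
Let $\lambda$ and $\psi>0$ be its Perron eigenvalue and eigenfunction, and let $Pf=T(\psi f)/(\lambda\psi)$ be the associated Markov kernel. Since $0\le H_v\le Cnw$, we have $\max\psi\le e^{Cnw}\min\psi$. By \eqref{gauge}, $\psi\circ R=\psi$ and $P$ commutes with $R$. We claim that
\begin{equation}\label{osc}
\mathrm{osc}\bigl(P^{\ell_k-2}f\bigr)\le Ke^{-2^k}\|f\|_\infty .
\end{equation}

The claim implies the proposition. Condition a Gibbs measure on the edges of level greater than $k$, and sum over all but the first two edges of a wire of level $k$. This gives the factor $T^{\ell_k-2}f$, where $f=e^{-H_p}$ and $p$ is the end of the wire. By \eqref{osc} this factor is proportional to $\psi\cdot(1+O(Ke^{Cnw}e^{-2^k}))$. There are $b^k$ wires, and $b^ke^{Cnw}e^{-2^k}\to0$. So the influence of the conditioning on the levels below $k$ tends to zero.

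To prove \eqref{osc} we may assume that $f\circ R=e^{2\pi ij/n}f$ for some $j$. This property is preserved by $P$. By \eqref{moderate} it is enough to find a contraction by a factor $1-1/M_k$ in a bounded number of steps.

\smallskip
\emph{Case $j\ne0$.} By Lemma \ref{sweep}, the measure $P(\xi,\cdot)$ dominates $\epsilon$ times the sum of itself and of its image under $R$, with $\epsilon=\frac12e^{-Cw}$. Hence
\[
\|Pf\|_\infty\le\bigl(1-2\epsilon+\epsilon|1+e^{2\pi ij/n}|\bigr)\|f\|_\infty\le(1-1/M_k)\|f\|_\infty .
\]

\emph{Case $j=0$.} We couple two copies of the chain $P$ modulo rotations. Call $\xi$ \emph{ordered} if it is clean and its signs satisfy $|z|\ge z^*-\sqrt\delta\,n$. Let $I$ be the set of indices $i$ at which the sign of block $i$ differs from that of $\cos(2\pi i/n-\theta)$, where $\theta=\arg z$. Then
\[
2\sum_{i\in I}|\cos(2\pi i/n-\theta)|\le z^*-|z|\le\sqrt\delta\,n,
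\]
so that $|I|\le C\delta^{1/4}n$. After a suitable rotation, the last columns of two ordered configurations therefore differ in at most $C\delta^{1/4}nw$ spins. Two copies which are both ordered can thus be made equal modulo rotations in one step, with probability at least $1/M_k$.

It remains to see that ordered configurations are frequent. Let $\cO$ be the set of configurations whose blocks are all pure, with a fixed vector of signs attaining $z^*$. By Lemma \ref{pure} and symmetry, $m(\cO)\ge3^{-n}$. By \eqref{reduced}, $H_v\le C\delta nw$ on $\cO\times\cO$. Hence $\lambda\ge3^{-n}e^{-C\delta nw}$.

In the other direction, the configurations which are not clean have $m$-measure at most $2^ne^{-nw}$. If $\xi'$ is clean but not ordered, the summand $50(z^*-|z_e|)$ of $U_v$ gives $H_v(\xi,\xi')\ge\sqrt\delta\,nw$ for all $\xi$. So
\[
T\one_{\{\text{not ordered}\}}\le Ke^{-\sqrt\delta\,nw},\qquad T1\le1 .
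\]
From any starting point, the probability that the chain is not ordered at $L/3$ or more of the times $1,\dots,L$ is then at most
\[
e^{Cnw}\,2^L\lambda^{-L}\bigl(Ke^{-\sqrt\delta\,nw}\bigr)^{L/3}\le e^{Cnw}\bigl(Ke^{-\sqrt\delta\,nw/4}\bigr)^L .
\]
For a suitable $L=L(\delta)$ and large $k$ this is less than $1/4$. With probability at least $1/2$, two independent copies are therefore simultaneously ordered at some time up to $L$. It follows that $P^{L+1}$ contracts the oscillation of $R$-invariant functions by a factor $1-1/M_k$.
\end{proof}

\section{Some further observations}
\subsection{The role of the dimension and of the gears}
The ratio $\ell_k/b^k$ is the electrical resistance of level $k$, and the series in \eqref{series} converges because this resistance decays fast enough. In $\bbZ^d$ there is room for about $\ell^{d-1}$ wires of length $\ell$. The resistance can thus decay only if $d\ge3$, in agreement with \cite{HS}.

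The gears work against this decay, since they produce the factor $2^k$ in \eqref{series}. They are needed in \eqref{activity}. If the links were ordinary edges, the factor $4^{-k}$ would be absent there, and nothing would compensate for the loss $M_k$ in Proposition \ref{slip}.

\subsection{Open problems}
The main remaining question is whether a \emph{translation invariant} stochastic Ising model can have a non-Gibbs stationary measure. Our results show that a proof of impossibility in $d\ge3$, for instance for the ferromagnet on $\bbZ^3$, cannot rest only on detailed balance, finite range and positivity of the rates, nor on these together with uniqueness of the Gibbs measure.

In Theorem \ref{kcsm} the tree is drawn by sites which are blocked forever. We do not know whether a KCSM can have a non-reversible stationary measure under which every site can be emptied. Nor do we know whether the standard Fredrickson--Andersen models admit a stationary current.

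\begin{thebibliography}{99}

\bibitem{CMRT} N.~Cancrini, F.~Martinelli, C.~Roberto and C.~Toninelli, \emph{Kinetically constrained spin models}, Probab. Theory Related Fields \textbf{140} (2008), 459--504; arXiv:math/0610106.

\bibitem{Tsirelson} B.~S. Cirel'son (Tsirelson), \emph{Reliable storage of information in a system of unreliable components with local interactions}, Lecture Notes in Math., vol.~653, Springer, 1978, pp.~15--30.

\bibitem{DC} G.~De las Cuevas and T.~S. Cubitt, \emph{Simple universal models capture all classical spin physics}, Science \textbf{351} (2016), 1180--1183.

\bibitem{GHM} H.-O. Georgii, O.~H\"aggstr\"om and C.~Maes, \emph{The random geometry of equilibrium phases}, Phase Transitions and Critical Phenomena, vol.~18, Academic Press, 2001, pp.~1--142.

\bibitem{Holley} R.~Holley, \emph{Free energy in a Markovian model of a lattice spin system}, Comm. Math. Phys. \textbf{23} (1971), 87--99.

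\bibitem{HS} R.~Holley and D.~Stroock, \emph{In one and two dimensions, every stationary measure for a stochastic Ising model is a Gibbs state}, Comm. Math. Phys. \textbf{55} (1977), 37--45.

\bibitem{JK} B.~Jahnel and J.~K\"oppl, \emph{On the long-time behaviour of reversible interacting particle systems in one and two dimensions}, preprint (2023).

\bibitem{JS} M.~Jerrum and A.~Sinclair, \emph{Approximating the permanent}, SIAM J. Comput. \textbf{18} (1989), 1149--1178.

\bibitem{KL} G.~Kordzakhia and S.~P. Lalley, \emph{Ergodicity and mixing properties of the Northeast model}, J. Appl. Probab. \textbf{43} (2006), 782--792.

\bibitem{LB} N.~Le Roux and Y.~Bengio, \emph{Representational power of restricted Boltzmann machines and deep belief networks}, Neural Comput. \textbf{20} (2008), 1631--1649.

\bibitem{Liggett} T.~M. Liggett, \emph{Interacting particle systems}, Springer, 1985.

\bibitem{SFlour} F.~Martinelli, \emph{Lectures on Glauber dynamics for discrete spin models}, Lecture Notes in Math., vol.~1717, Springer, 1999, pp.~93--191.

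\bibitem{MST} F.~Martinelli, A.~Shapira and C.~Toninelli, \emph{Long time behaviour of one facilitated kinetically constrained models: results and open problems}, arXiv:2510.20461.

\bibitem{Schnakenberg} J.~Schnakenberg, \emph{Network theory of microscopic and macroscopic behavior of master equation systems}, Rev. Mod. Phys. \textbf{48} (1976), 571--585.

\bibitem{SZ} D.~Stroock and B.~Zegarli\'nski, \emph{The logarithmic Sobolev inequality for discrete spin systems on a lattice}, Comm. Math. Phys. \textbf{149} (1992), 175--193.

\bibitem{Widom} B.~Widom, \emph{Some topics in the theory of fluids}, J. Chem. Phys. \textbf{39} (1963), 2808--2812.

\end{thebibliography}

\end{document}
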